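# Sharp convergence rates in mean field control, with and without state constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the optimal control of $N$ diffusing particles with its mean field limit, for smooth costs that need not be convex. Without constraints, we prove that the values differ by $O(\log N/N)$, with no uniqueness or stability assumption on the optimizers. This rate is optimal, and improves the known global rate $N^{-1/2}$. When the empirical measure must satisfy a constraint almost surely at all times, we prove that the optimal rate is $N^{-2/3}$. We compute the coefficient of $N^{-2/3}$ in terms of the Lagrange multiplier of the limit problem and the first zero of the Airy function. Consequences include a selection principle among optimizers, second-order large deviation asymptotics, and a quantitative Gibbs conditioning principle on path space.

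## 1. Introduction

### 1.1 Setting

Let $\mathcal P_1$ be the space of probability measures on $\mathbb R^d$ with finite first moment, with the Wasserstein distance $d_1$. Let $\mathcal X=C([0,T];\mathcal P_1)$, and write $\langle\varphi,\mu\rangle=\int\varphi\,d\mu$. For $\Gamma:\mathcal P_1\to\mathbb R$, let $\Gamma'_\mu(x)=\frac{\delta\Gamma}{\delta m}(\mu,x)$ be the linear derivative, normalized by $\Gamma'_\mu(0)=0$. The spatial gradient is $D$.

We assume the following throughout.

- **(A1)** $H\in C^4(\mathbb R^d\times\mathbb R^d)$. The function $H$ and its derivatives are bounded on each set $\mathbb R^d\times B_R$. Moreover $|H_x|\le C(1+|p|)$ and $\Lambda^{-1}I\le H_{pp}\le\Lambda I$.
- **(A2)** $F,G:\mathcal P_1\to\mathbb R$ are bounded below. The derivatives $D^jF'_\mu$ and $D^jG'_\mu$ are bounded for $1\le j\le5$. For $j=1,2$ they are Lipschitz in $\mu$, uniformly in $x$.
- **(A3)** $\Psi:\mathcal P_1\to\mathbb R$ is convex and has linear derivatives up to order three. Their mixed spatial derivatives of order one to five in each variable are bounded and continuous. Moreover $\langle|D\Psi'_\mu|^2,\mu\rangle>0$ whenever $\Psi(\mu)=0$.

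These are the structural assumptions of Daudin [D1], with more derivatives. The unconstrained case is $\Psi\equiv-1$. Put $L(x,q)=\sup_p\{-p\cdot q-H(x,p)\}$.

**The limit problem.** A *pair* $(m,a)$ consists of a flow $m\in\mathcal X$ and a Borel field $a$ with finite energy $\int_0^T\langle|a_t|^2,m_t\rangle dt$, such that $\partial_tm+\operatorname{div}(am)=\Delta m$. It is *admissible* if $\Psi(m_t)\le0$ for all $t$. Its cost is
$$J(m,a)=\int_0^T\big[\langle L(\cdot,a_t),m_t\rangle+F(m_t)\big]dt+G(m_T).$$
Let $U(m_0)$ be the infimum over admissible pairs starting from $m_0$, and let $\mathcal S(m_0)\subset\mathcal X$ be the set of optimal flows.

**The particle problem.** For $\mathbf x\in(\mathbb R^d)^N$, put $m_{\mathbf x}=\frac1N\sum\delta_{x^i}$. A *system* starting from $\mathbf x$ is a process
$$dX^i_t=\alpha^i_t\,dt+\sqrt2\,dW^i_t,\qquad X_0^i=x^i,\qquad \mu_t=m_{\mathbf X_t},$$
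on any filtered probability space, with independent Brownian motions and square-integrable progressive controls. It is *admissible* if, almost surely, $\Psi(\mu_t)\le0$ for all $t$. Let $V^N(\mathbf x)$ be the infimum of $\mathbb E\,\mathcal C$ over admissible systems, where
$$\mathcal C=\int_0^T\Big[\frac1N\sum_iL(X^i_t,\alpha^i_t)+F(\mu_t)\Big]dt+G(\mu_T).$$
The controls constructed for our upper bounds are adapted to the Brownian filtration and keep $\Psi(\mu_t)<0$. The results therefore also hold for the strong formulation and for the strict constraint.

We fix $M\ge1$ and take initial data in the $d_1$-compact set
$$\mathcal K=\{m_0:\ \langle|x|^2,m_0\rangle\le M,\ \Psi(m_0)\le-1/M\}.$$

### 1.2 Previous results

**Without constraints.** The first algebraic rate for nonconvex costs is due to Cardaliaguet, Daudin, Jackson and Souganidis [CDJS]. On the torus, Daudin, Delarue and Jackson [DDJ] proved
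$$-CN^{-1/2}\le V^N-U\le C/N$$
for costs that are Lipschitz and semiconcave in a negative Sobolev space. To our knowledge this is the best global bound, even for $C^\infty$ costs.

The rate $1/N$ holds locally in the region where the optimizer is unique and stable [CJMS]. Munoz [Mu] found the optimal, dimension-dependent exponents for costs that are only Lipschitz.

In the finite-dimensional analogue, the vanishing viscosity problem, the optimal rate is $\varepsilon|\log\varepsilon|$ [CD, CG]. Chaintron and Daudin [CD, §1.3] note that the mean field rate for regular costs could be better than $N^{-1/2}$ but not better than $\log N/N$, and leave the question open.

**With constraints.** Daudin [D1] proved that an optimal pair satisfies $a=-H_p(x,Du)$, where, with $\psi_t=\Psi'_{m_t}$,
$$-\partial_tu-\Delta u+H(x,Du)=F'_{m_t}+\nu(t)\psi_t,\qquad u_T=G'_{m_T}+\eta\psi_T.\tag{1.1}$$
The multipliers $\nu\in L^\infty(0,T)$ and $\eta$ are nonnegative and vanish where the constraint is inactive. In [D2] he proved $V^N\to U$ by compactness. We know of no rate for this convergence.

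Chaintron and Conforti [CC] studied the limit in the associated Gibbs conditioning principle and raised the question of a rate in $N$. For related finite-dimensional stationary problems, Han and Tu [HT] obtained the rate $\sqrt\varepsilon$.

### 1.3 New results

**Theorem 1.** *Let $\Psi\equiv-1$. There is $C$ such that, for all $N\ge2$ and $m_{\mathbf x}\in\mathcal K$,*
$$-C\,\frac{\log N}{N}\le V^N(\mathbf x)-U(m_{\mathbf x})\le\frac CN.$$
*The logarithm cannot be removed.*

For periodic data this is a uniform bound on the torus. It answers the question of [CD] for smooth costs. We do not treat costs that are only semiconcave.

**Theorem 2.** *For general $\Psi$, there is $C$ such that, for all $N\ge2$ and $m_{\mathbf x}\in\mathcal K$,*
$$-C\,\frac{\log N}{N}\le V^N(\mathbf x)-U(m_{\mathbf x})\le CN^{-2/3}.$$
*The order $N^{-2/3}$ cannot be improved.*

For an optimal flow $m$, define
$$\sigma(t)=\langle|D\psi_t|^2,m_t\rangle,\qquad \kappa(t)=\langle D\psi_t\cdot H_{pp}(\cdot,Du_t)D\psi_t,m_t\rangle,\qquad \gamma=\frac{2\sigma^2}{\kappa},\tag{1.2}$$
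with $\gamma=0$ where $\sigma=0$. Let $-\omega=-2.338\ldots$ be the largest zero of the Airy function $\mathrm{Ai}$, and set
$$\mathcal A(m)=\omega\int_0^T\gamma(t)^{1/3}\,\nu(t)^{2/3}\,dt.$$
Lemma 2.4 shows that $\mathcal S(m_0)$ is compact and that $\mathcal A$ is well defined and continuous on it.

**Theorem 3.** *Let $m_{\mathbf x^N}\in\mathcal K$ converge to $m_0$.*

*(a) If $\mathcal S(m_0)=\{m\}$, then*
$$V^N(\mathbf x^N)=U(m_{\mathbf x^N})+\mathcal A(m)\,N^{-2/3}+o(N^{-2/3}).$$

*(b) In general, let $\tilde{\mathcal A}$ be any bounded continuous extension of $\mathcal A$ from $\mathcal S(m_0)$ to $\mathcal X$. Then*
$$V^N(\mathbf x^N)=\tilde U_N+o(N^{-2/3}),\qquad \tilde U_N:=\inf\big\{J(m,a)+N^{-2/3}\tilde{\mathcal A}(m)\big\},$$
*where the infimum is over admissible pairs starting from $m_{\mathbf x^N}$.*

*(c) Suppose that $d_1(m_{\mathbf x^N},m_0)=o(N^{-2/3})$, as when all particles start from one fixed point. Then*
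$$N^{2/3}\big(V^N(\mathbf x^N)-U(m_0)\big)\to\min_{\mathcal S(m_0)}\mathcal A.$$
*For any $o(N^{-2/3})$-optimal systems, the distance from $\mu$ to the set of minimizers of $\mathcal A$ on $\mathcal S(m_0)$ tends to zero in probability.*

For the next statement, let $\mathbf R^N$ be the law of independent diffusions $dX^i=b_0(X^i)dt+\sqrt2\,dW^i$ started from $\mathbf x^N$, with $b_0\in C_b^4$. Let $E_N=\{\Psi(\mu_t)\le0\text{ for all }t\}$. Take $H=|p|^2-b_0\cdot p$ and $F=G=0$. The optimal pair $(m,a)$ is then unique.

**Corollary 4.** *If $m_{\mathbf x^N}\in\mathcal K$ converges to $m_0$, then*
$$\log\mathbf R^N(E_N)=-N\,U(m_{\mathbf x^N})-\omega N^{1/3}\int_0^T\sigma^{1/3}\nu^{2/3}dt+o(N^{1/3}).$$
*If all particles start from $x_0$, let $P$ be the path law of the diffusion with drift $a$ started from $x_0$. The law $\mathbf Q^{N,j}$ of the first $j$ paths conditioned on $E_N$ satisfies the relative entropy bound*
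$$\operatorname{Ent}(\mathbf Q^{N,j}\,|\,P^{\otimes j})\le C\,j\,N^{-2/3},\qquad1\le j\le N.$$

### 1.4 Method

The nonconvex part of the cost is a compact perturbation of the kinetic energy. We show that a quadratic penalty on finitely many linear statistics of the path compensates for it. Their number does not depend on $N$. We compare each realization of the particle system with the optimizer of a penalized problem, chosen after seeing the whole realization. Only polynomially many choices are needed, so this anticipation costs $\log N/N$.

This argument is related to the finite-dimensional reduction in Laplace asymptotics [Bo] and to the covering method of nonlinear large deviations [ChD]. It does not require a quadratic Hamiltonian.

The exponent $2/3$ arises as follows. Where the constraint is active, the slack $Y=-\Psi(\mu_t)$ has diffusivity $\sigma/N$. Giving it a drift $b$ costs $b^2/(2\kappa)$, and the slack itself costs $\nu Y$. The ergodic value of this scalar problem is the lowest Dirichlet eigenvalue of $-\gamma N^{-2}\partial_Y^2+\nu Y$ on $(0,\infty)$, namely $\omega\gamma^{1/3}\nu^{2/3}N^{-2/3}$. The same mechanism governs Brownian motion above a curved barrier [FS].

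Below, constants $c,C$ may depend on the data, on $M$, and on parameters already fixed. They never depend on $N$, on $\mathbf x$, on the control, or on the parameter $\theta$ introduced next.

## 2. The limit problem and its penalizations

Put $\mathfrak b(x,q,p)=L(x,q)+q\cdot p+H(x,p)$. If $a=-H_p(x,p)$, convex duality gives
$$\tfrac1{2\Lambda}|q-a|^2\le\mathfrak b\le\tfrac\Lambda2|q-a|^2,\qquad|p+L_q(x,q)|\le\Lambda|q-a|,\qquad L_{qq}(x,a)=H_{pp}(x,p)^{-1}.\tag{2.1}$$
Let $\|\varphi\|_n=\sup\frac{|\varphi|}{1+|x|}+\sum_{j=1}^n\|D^j\varphi\|_\infty$. Besides the chain rule along flows, we use two facts from [D1].

**(F1)** ([D1, Proposition 1.1 and Lemma 4.1].) The second moments of a pair are bounded in terms of its energy and its initial second moment. From each $m_0\in\mathcal K$ there is a *Slater pair*, with energy at most $C$ and $\Psi(m_t)\le-1/(2M)$ for all $t$.

**(F2)** ([D1, Theorem 1.1 and Lemma 3.3].) Let $t\mapsto f_t$ be continuous for $\|\cdot\|_4$, and let $\|g\|_5<\infty$. Then
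$$-\partial_tu-\Delta u+H(x,Du)=f,\qquad u_T=g$$
has a solution with $\sup_t\|u_t\|_4$ bounded in terms of $\int\|f_t\|_4dt$ and $\|g\|_4$. Every pair $(m',a')$ starting from $m_0\in\mathcal K$ satisfies
$$\int_0^T\langle L(\cdot,a'_t)+f_t,m'_t\rangle dt+\langle g,m'_T\rangle=\langle u_0,m_0\rangle+\int_0^T\langle\mathfrak b(\cdot,a'_t,Du_t),m'_t\rangle dt.\tag{2.2}$$

Fix a sequence $(\zeta_l)$ that is dense in $C_c^\infty(\mathbb R^d)$ for the $C^2_b$ norm.

**Lemma 2.1.** *Let $m^j\in\mathcal X$ and Borel fields $a^j$ have uniformly bounded second moments and energies, with $\Psi(m^j_t)\le0$. Suppose that, for every $l$,*
$$\sup_t\Big|\langle\zeta_l,m^j_t-m^j_0\rangle-\int_0^t\langle a^j_s\cdot D\zeta_l+\Delta\zeta_l,m^j_s\rangle ds\Big|\to0.$$
*Then a subsequence of $m^j$ converges in $\mathcal X$ to the flow of an admissible pair $(m,a)$ with $J(m,a)\le\liminf J(m^j,a^j)$.*

*Proof.* The paths take values in a compact subset of $\mathcal P_1$, and each sequence $\langle\zeta_l,m^j_\cdot\rangle$ is equicontinuous. Hence a subsequence converges in $\mathcal X$. We may assume that the bounded measures $a^jm^j\,dt$ converge weak-$*$, and the equation passes to the limit.

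The kinetic cost is the supremum, over $p\in C_c([0,T]\times\mathbb R^d;\mathbb R^d)$, of $\int\langle-p\cdot a-H(\cdot,p),m_t\rangle dt$. It is therefore lower semicontinuous, and the limiting flux has the form $am$ with finite energy. ∎

An *observable* is a map $\Pi:\mathcal X\to\mathbb R^k$ of the form
$$\Pi(m)=\int_0^T\langle\pi_t,m_t\rangle dt+\langle\pi^T,m_T\rangle,$$
where $\pi$ and $\pi^T$ are smooth and compactly supported. Put $|\Pi|=1+\sup_t\|\pi_t\|_5+\|\pi^T\|_5$. For $\theta\in\mathbb R^k$, define
$$U_\theta(m_0)=\min\big\{J(m,a)+|\Pi(m)-\theta|^2\big\}\ \ge\ U(m_0),$$
the minimum being over admissible pairs from $m_0\in\mathcal K$. It is attained, by (F1) and Lemma 2.1.

We call a minimizer an *extremal*, and we call $|\Pi|\,(U_\theta(m_0)-U(m_0))^{1/2}$ its *defect*. Optimal pairs are extremals of defect zero, with $\Pi=0$ and $\theta=0$. For an extremal, set
$$f_t=F'_{m_t}+2(\Pi(m)-\theta)\cdot\pi_t,\qquad g=G'_{m_T}+2(\Pi(m)-\theta)\cdot\pi^T,\qquad y(t)=-\Psi(m_t).$$
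Since $|\Pi(m)-\theta|^2\le U_\theta-U$, the added terms have $\|\cdot\|_5$ norm at most twice the defect. We keep the notation $\psi,\sigma,\kappa,\gamma$ of §1.

The next proposition extends the regularity theorem of [D1] to extremals. Its last two steps are an obstacle-problem argument of Lewy–Stampacchia type.

**Proposition 2.2.** *Every extremal satisfies $a=-H_p(x,Du)$, where*
$$-\partial_tu-\Delta u+H(x,Du)=f+\nu\psi,\qquad u_T=g+\eta\psi_T,\qquad\nu y=0,\qquad\eta\,y(T)=0.\tag{2.3}$$
*Here $0\le\nu,\eta\le C_0$. The derivatives $Du,D^2u,D^3u$ are bounded by $C_0$ and $C_0$-Lipschitz in $x$, and $Du$ is $C_0$-Lipschitz in $t$. For some $c_0\in(0,\frac1{4M})$,*
$$\sigma(t)\ge c_0\quad\text{whenever }y(t)\le2c_0.\tag{2.4}$$
*The constants $c_0,C_0$ depend only on the data, on $M$, and on an upper bound for the defect. They do not otherwise depend on $\Pi$. Finally,*
$$\kappa\nu=\mathfrak f\,\mathbf 1_{\{y=0\}}\quad\text{a.e.},\tag{2.5}$$
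*where, with $\mathcal L=a\cdot D+\Delta$,*
$$\mathfrak f(t)=-\big\langle\mathcal L^2\psi+\mathcal L\partial_t\psi+D\psi\cdot H_{pp}(\cdot,Du)\,D\big(\Delta u-H(\cdot,Du)+f\big),\,m_t\big\rangle.$$

*Proof. Step 1: a multiplier.* In the variables $(m,am)$, the kinetic cost and the admissible set are convex. Differentiating the other terms along segments shows that $(m,a)$ minimizes the left side of (2.2), denoted $J^{\rm lin}$, among admissible pairs.

Apply the convex multiplier theorem [Lu, §8.3] to the constraint with values in $C([0,T])$; the Slater pair supplies the required strict inequality. We obtain a finite measure $\lambda\ge0$, carried by $\{y=0\}$, such that $(m,a)$ minimizes $J^{\rm lin}(m',a')+\int\Psi(m'_t)\,d\lambda$ among all pairs from $m_0$.

Coercivity gives $J^{\rm lin}\ge-C$. Comparison with the Slater pair then gives $\lambda([0,T])\le C$. Linearizing once more, $(m,a)$ minimizes $J^{\rm lin}(m',a')+\int\langle\psi_t,m_t'\rangle d\lambda$.

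*Step 2: the adjoint.* Approximate $\lambda$ weakly by continuous densities $\lambda_j\ge0$, and apply (F2) with source $f+\lambda_j\psi$. The solutions $u^j$ are bounded in $\|\cdot\|_4$. The functions $u^j_t-\int_t^T\psi_s\lambda_j(s)ds$ are uniformly Lipschitz in time, locally in space. Hence a subsequence of $u^j_t$ converges in $C^3_{\rm loc}$, at each $t<T$ that is not an atom of $\lambda$, to a solution of
$$u_t=g+\int_t^T\big(\Delta u-H(\cdot,Du)+f\big)ds+\int_{(t,T]}\psi_s\,d\lambda(s).\tag{2.6}$$
We use (2.6) to define $u_t$ for all $t<T$. The spatial bounds persist.

Since $\lambda(\{0\})=0$, identity (2.2) passes to the limit. Its last term vanishes for the feedback $-H_p(x,Du)$, so minimality forces $a=-H_p(x,Du)$. In particular $a$ is bounded, and $m_t$ stays in a fixed compact subset of $\mathcal P_1$. Now (A3) gives (2.4).

*Step 3: a bounded density.* By the chain rule and (A3), $D\psi$ and $D^2\psi$ are Lipschitz in time. Also $y'=-\mathsf v$ a.e., where $\mathsf v(t)=\langle\mathcal L\psi_t,m_t\rangle$. By (2.6),
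$$Du_t-Du_s=-\lambda((s,t])\,D\psi_s+O(t-s),\qquad s<t<T.$$
The function $\mathcal L\psi_t$ has two bounded derivatives, so $\langle\mathcal L\psi_t,m_t-m_s\rangle=O(t-s)$. Uniform convexity of $H$ gives
$$\mathsf v(t)-\mathsf v(s)\ge\Lambda^{-1}\sigma(s)\,\lambda((s,t])-C(t-s).$$
Thus $y$ is semiconcave. At an interior zero $t$ it has a minimum, so $\mathsf v(t-)=\mathsf v(t)=0$. For interior zeros $s\le t$, the last display and (2.4) give $\lambda([s,t])\le C(t-s)$.

Since $\lambda$ is carried by the zeros of $y$, it follows that $\lambda=\nu\,dt+\eta\delta_T$ with $\nu\le C$. This proves (2.3) and the time regularity.

*Step 4.* The function $\mathsf v$ is now Lipschitz. Differentiating it and using (2.3) gives $y''=\mathfrak f-\kappa\nu$. Since $y''=0$ a.e. on $\{y=0\}$, (2.5) follows. ∎

**Lemma 2.3.** *For fixed $\Pi$, the map $(m_0,\theta)\mapsto U_\theta(m_0)$ is continuous on $\mathcal K\times\mathbb R^k$. The function $U$ is Lipschitz on $\mathcal K$.*

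*Proof.* Lower semicontinuity follows from Lemma 2.1. Take an extremal from $m_0$, and run its Lipschitz feedback from another point $m_0'\in\mathcal K$. The flow and the cost change by at most $Cd_1(m_0,m_0')$.

To restore admissibility, take a convex combination with the Slater pair from $m_0'$, giving the latter a weight $O(d_1(m_0,m_0'))$. The flow changes, and the cost increases, by at most the same order. This proves upper semicontinuity. For $U$, the constants are uniform. ∎

**Lemma 2.4.** *An optimal flow determines $Du$ and $\nu$. Suppose that a sequence of extremals has defects tending to zero and initial data tending to $m_0$. Then, along a subsequence, $m^j\to m\in\mathcal S(m_0)$, the functions $\sigma^j,\kappa^j,\gamma^j$ converge uniformly to $\sigma,\kappa,\gamma$, and $\nu^j\to\nu$ in $L^2$ and a.e.*

*In particular, $\mathcal S(m_0)$ is compact and $\mathcal A$ is continuous on it.*

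*Proof.* By strict convexity of $L$, an optimal flow determines its optimal drift $m_t\,dt$-a.e. The measure $m_t$ has full support for $t>0$, so $Du$ is determined. Then (2.4) and (2.5) determine $\nu$.

By Proposition 2.2 and interpolation, along a subsequence $m^j$ converges in $\mathcal X$, and $u^j$ converges locally uniformly with three spatial derivatives. We may also assume that $\nu^j\rightharpoonup\nu$ in $L^2$ and $\eta^j\to\eta$. The limit is optimal by Lemma 2.3. It satisfies (2.3) with $\Pi=0$, and hence also (2.5).

The formulas for $\sigma,\kappa,\gamma,\mathfrak f$ show that these functions converge uniformly. By (2.5),
$$\int(\kappa^j\nu^j)^2=\int\mathfrak f^j\kappa^j\nu^j\ \longrightarrow\ \int\mathfrak f\kappa\nu=\int(\kappa\nu)^2.$$
So $\kappa^j\nu^j\to\kappa\nu$ strongly in $L^2$. By (2.4), $\nu^j=\kappa^j\nu^j/\max(\kappa^j,c_0/\Lambda)$, and therefore $\nu^j\to\nu$ strongly. ∎

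## 3. Pathwise estimates

In this section we fix $m_{\mathbf x}\in\mathcal K$, an extremal from $m_{\mathbf x}$ of defect at most one, and an admissible system from $\mathbf x$. Write $\langle\mathbf x,\mathbf z\rangle_N=\frac1N\sum x^i\cdot z^i$, with norm $|\cdot|_N$. Put
$$Y_t=-\Psi(\mu_t)\ge0,\qquad\beta^i_t=\alpha_t^i-a_t(X^i_t),\qquad\mathcal B=\frac1N\sum_i\int_0^T\mathfrak b\big(X^i_t,\alpha^i_t,Du_t(X^i_t)\big)dt.$$

Let $d\bar X^i=a_t(\bar X^i)dt+\sqrt2\,dW^i$, with $\bar X^i_0=x^i$ and the same Brownian motions. These particles are independent, and their empirical measure satisfies $\mathbb E\bar\mu_t=m_t$. Put $\mathsf d_t=|\mathbf X_t-\bar{\mathbf X}_t|_N$. By (2.1) and Gronwall's lemma,
$$\sup_t\mathsf d_t^2+\int_0^T|\beta_t|_N^2dt\le C\mathcal B.\tag{3.1}$$

Define the Taylor remainders
$$R_\Gamma(\mu,m)=\Gamma(\mu)-\Gamma(m)-\langle\Gamma'_m,\mu-m\rangle,\qquad\mathcal R=\int_0^TR_F(\mu_t,m_t)dt+R_G(\mu_T,m_T).$$

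**Lemma 3.1.** *Let $\lambda=\nu\,dt+\eta\delta_T$ and $\mathcal M^u=\frac{\sqrt2}N\sum_i\int_0^TDu_t(X^i_t)\cdot dW^i_t$. Almost surely,*
$$\begin{aligned}\mathcal C+|\Pi(\mu)-\theta|^2={}&U_\theta(m_{\mathbf x})+\mathcal B+\mathcal M^u+\mathcal R+|\Pi(\mu)-\Pi(m)|^2\\&+\int\big[Y_t+R_\Psi(\mu_t,m_t)\big]d\lambda(t).\end{aligned}\tag{3.2}$$

*Proof.* Apply Itô's formula to $\langle u_t,\mu_t\rangle$ and use (2.3). This gives
$$\int_0^T\Big[\frac1N\sum_iL(X^i,\alpha^i)+\langle f_t,\mu_t\rangle\Big]dt+\langle g,\mu_T\rangle+\int\langle\psi_t,\mu_t\rangle d\lambda=\langle u_0,m_{\mathbf x}\rangle+\mathcal B+\mathcal M^u.$$
The same identity holds for $(m,a)$, without the last two terms. Subtract the two identities, and expand $F$, $G$ and $|\Pi-\theta|^2$ around $m$. Finally, for $\lambda$-a.e. $t$ we have $y(t)=0$, so that $-\langle\psi_t,\mu_t-m_t\rangle=Y_t+R_\Psi(\mu_t,m_t)$. ∎

Call a random variable $\Xi$ *negligible* if $\|\Xi\|_{L^p}\le Cp/N$ for all $p\ge2$. Say that $\Gamma$ is of class $C^{1,1}$ if $D\Gamma'_\mu(x)$ is bounded and Lipschitz in $(\mu,x)$.

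**Lemma 3.2.** *(i) There are numbers $\rho_N\to0$, with $\rho_N\ge N^{-1/8}$, such that the event*
$$\mathcal G=\Big\{\sup_t|\bar{\mathbf X}_t|_N\le C,\ \ \sup_td_1(\bar\mu_t,m_t)<\rho_N\Big\}$$
*satisfies $\mathbb P(\mathcal G^c)\le Ce^{-\sqrt N}$.*

*(ii) Let $\Gamma$ be of class $C^{1,1}$, and put $S_t^2=\langle|D\Gamma'_{\bar\mu_t}-D\Gamma'_{m_t}|^2,\bar\mu_t\rangle$. Uniformly in $t$, we have $|\mathbb E\Gamma(\bar\mu_t)-\Gamma(m_t)|\le C/N$, and the variables*
$$|\Gamma(\bar\mu_t)-\Gamma(m_t)|^2,\qquad S_t^2,\qquad R_\Gamma(\bar\mu_t,m_t)$$
*are negligible.*

*Proof.* The path $\bar{\mathbf X}$ is a Lipschitz function of the noise, from the Cameron–Martin norm to the uniform Euclidean norm, with a constant independent of $N$. Thus Gaussian concentration applies. So does the Gaussian Poincaré inequality in $L^p$ [Pi]:
$$\|\varphi(\bar{\mathbf X}_t)-\mathbb E\varphi(\bar{\mathbf X}_t)\|_{L^p}\le C\sqrt p\,\big\||\nabla\varphi|(\bar{\mathbf X}_t)\big\|_{L^p}.\tag{3.3}$$

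(i) For $\zeta\in C_c^\infty$, Itô's formula and independence give $\mathbb E\sup_t|\langle\zeta,\bar\mu_t-m_t\rangle|\le C_\zeta N^{-1/2}$. For each $\varepsilon>0$, finitely many such $\zeta$ approximate every 1-Lipschitz function vanishing at $0$ to within $\varepsilon(1+|x|^2)$. Hence $\mathbb E\sup_td_1(\bar\mu_t,m_t)\to0$, uniformly in $\mathbf x$ and in the extremal. Both suprema defining $\mathcal G$ are $CN^{-1/2}$-Lipschitz in the noise, and (i) follows.

(ii) We drop $t$. Let $Z^i$ be any independent variables with laws $p_i$ and uniformly bounded variances. Put $\eta_j=\frac1N\big(\sum_{i\le j}\delta_{Z^i}+\sum_{i>j}p_i\big)$. In the expansion of $\Gamma(\eta_j)-\Gamma(\eta_{j-1})$, the linear term has mean zero. The remainder is at most $Cd_1(\eta_j,\eta_{j-1})^2$, which has mean $O(N^{-2})$. Therefore
$$|\mathbb E\Gamma(m_{\mathbf Z})-\Gamma(\mathbb Em_{\mathbf Z})|\le C/N.\tag{3.4}$$
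With (3.3), this proves both assertions about $\Gamma(\bar\mu)-\Gamma(m)$.

Next let $\varrho(\mathbf z)=R_\Gamma(m_{\mathbf z},m)$. Its gradient for $\langle\cdot,\cdot\rangle_N$ is
$$V^i(\mathbf z)=D\Gamma'_{m_{\mathbf z}}(z^i)-D\Gamma'_m(z^i).$$
This field is bounded and Lipschitz for $|\cdot|_N$, and $S=|V(\bar{\mathbf X})|_N$.

Put $v^i=\mathbb E[V^i(\bar{\mathbf X})\,|\,\bar X^i]$ and $e^2=\mathbb E|v|_N^2$. For $j\neq i$, the function $V^i$ is $C/N$-Lipschitz in $z^j$. The Efron–Stein inequality therefore gives $\mathbb ES^2\le e^2+C/N$.

To bound $e$, take $s\in(0,1)$ and $\mathbf Z=\bar{\mathbf X}+sv$. The components of $\mathbf Z$ are independent, and $d_1(\mathbb Em_{\mathbf Z},m)\le se$. Taylor's formula and (3.4) give
$$-C/N+se^2-Cs^2e^2\le\mathbb E\varrho(\mathbf Z)\le R_\Gamma(\mathbb Em_{\mathbf Z},m)+C/N\le Cs^2e^2+C/N.$$
A small fixed $s$ gives $e^2\le C/N$, so $\mathbb ES^2\le C/N$.

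Since $S$ is $CN^{-1/2}$-Lipschitz, (3.3) yields $\|S\|_{L^p}\le C\sqrt{p/N}$. Finally, $|\nabla\varrho|(\bar{\mathbf X})=S/\sqrt N$ and $|\mathbb E\varrho(\bar{\mathbf X})|\le C/N$. A further application of (3.3) shows that $\varrho(\bar{\mathbf X})$ is negligible. ∎

Three functionals govern the motion of the slack:
$$\mathsf v_t(\mu)=\langle a_t\cdot D\Psi'_\mu+\Delta\Psi'_\mu,\mu\rangle,\qquad\mathsf s(\mu)=\langle|D\Psi'_\mu|^2,\mu\rangle,$$
$$\mathsf k_t(\mu)=\langle D\Psi'_\mu\cdot H_{pp}(\cdot,Du_t)D\Psi'_\mu,\mu\rangle.$$
By (A3) and Proposition 2.2, they are bounded and of class $C^{1,1}$, with uniform constants. Their values at $m_t$ are $-y'(t)$, $\sigma(t)$ and $\kappa(t)$. Set
$$\mathcal Q=\int_0^T\sum_{\Gamma\in\{\mathsf v_t,\mathsf s,\mathsf k_t\}}|\Gamma(\mu_t)-\Gamma(m_t)|^2dt.$$

The following estimate replaces convexity of the costs.

**Lemma 3.3.** *For every $\varepsilon>0$ there is an observable $\Pi_\varepsilon$, depending only on $\varepsilon$, $M$ and the data, such that for large $N$*
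$$|\mathcal R|+\varepsilon^{-1}\mathcal Q\le\varepsilon\mathcal B+|\Pi_\varepsilon(\mu)-\Pi_\varepsilon(m)|^2+\Xi\quad\text{on }\mathcal G,$$
*where $\Xi$ is negligible.*

*Proof.* Let $\|\cdot\|_*$ be the norm dual to the class $\{|D\varphi|\le1,\ \operatorname{Lip}(D\varphi)\le1\}$. Then $\|\mu_t-\bar\mu_t\|_*\le\mathsf d_t$. Put $\mathsf n_t=\min(1,\|\mu_t-\bar\mu_t\|_*)$.

*Step 1: reduction to the weak norm.* For $\Gamma\in\{F,G,\Psi\}$,
$$R_\Gamma(\mu_t,m_t)=R_\Gamma(\mu_t,\bar\mu_t)+\langle\Gamma'_{\bar\mu_t}-\Gamma'_{m_t},\mu_t-\bar\mu_t\rangle+R_\Gamma(\bar\mu_t,m_t).$$
By (A2) and (A3), the first term is bounded by $C\min(1,\mathsf d_t)\|\mu_t-\bar\mu_t\|_*\le C\mathsf d_t\mathsf n_t$. Expanding the second term around $\bar{\mathbf X}_t$ gives
$$|R_\Gamma(\mu_t,m_t)|\le C\mathsf d_t\mathsf n_t+S_t\mathsf d_t+Cd_1(\bar\mu_t,m_t)\mathsf d_t^2+|R_\Gamma(\bar\mu_t,m_t)|.\tag{3.5}$$
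For the three functionals in $\mathcal Q$, we have $|\Gamma(\mu_t)-\Gamma(\bar\mu_t)|\le C\mathsf n_t$. By (3.1), Lemma 3.2 and Young's inequality, on $\mathcal G$ and for large $N$,
$$|\mathcal R|+\varepsilon^{-1}\mathcal Q\le\frac\varepsilon2\mathcal B+C_\varepsilon\Big(\int_0^T\mathsf n_t^2dt+\mathsf n_T^2\Big)+\Xi.\tag{3.6}$$

*Step 2: finitely many test functions.* Let $\delta\in(0,1)$. By truncation and the Arzelà–Ascoli theorem, there are finitely many $\varphi_j\in C_c^\infty$ such that each $\varphi$ in the above class satisfies $|D\varphi-D\varphi_j|\le\delta^2(1+|x|)$ for some $j$. Then
$$|\langle\varphi-\varphi_j,\mu_t-\bar\mu_t\rangle|\le\delta^2(1+|\bar{\mathbf X}_t|_N+\mathsf d_t)\,\mathsf d_t.$$
Put $e_j(t)=\langle\varphi_j,\mu_t-\bar\mu_t\rangle$. Treating the cases $\mathsf d_t\le1/\delta$ and $\mathsf d_t>1/\delta$ separately, we obtain on $\mathcal G$
$$\mathsf n_t\le C\delta\,\mathsf d_t+\max_j|e_j(t)|.\tag{3.7}$$

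*Step 3: finitely many time averages.* By Itô's formula, $e_j$ has drift bounded by $C_j(\mathsf d_t+|\beta_t|_N)$. Its martingale part has bracket at most $C_j/N$, so the squared supremum of that part is negligible.

Partition $[0,T]$ into intervals of length $\varsigma$, and choose a smooth probability density $\chi_l$ supported in each. By (3.1), the squared oscillation of $e_j$ on any of these intervals is at most $C_j\varsigma\mathcal B+\Xi$. Hence
$$\int_0^Te_j^2\,dt\le2\varsigma\sum_l\Big(\int\chi_le_j\,dt\Big)^2+C_j\varsigma\mathcal B+\Xi.\tag{3.8}$$

The numbers $\int\chi_le_j\,dt$ and $e_j(T)$ are the coordinates of $\Pi^0(\mu)-\Pi^0(\bar\mu)$ for an observable $\Pi^0$. By Lemma 3.2, $|\Pi^0(\bar\mu)-\Pi^0(m)|^2$ is negligible. Insert (3.7) and (3.8) into (3.6). Choose $\delta$ small, then $\varsigma$ small, and let $\Pi_\varepsilon$ be a large multiple of $\Pi^0$. ∎

## 4. The lower bound of order $\log N/N$

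Given an observable $\Pi$ with values in $\mathbb R^k$, let $\Theta_N$ be an $N^{-1/2}$-net of its bounded range, with $|\Theta_N|\le CN^{k/2}$. Let $\hat\theta$ be a point of $\Theta_N$ nearest to $\Pi(\mu)$. This random variable depends on the whole trajectory. We abbreviate $U=U(m_{\mathbf x})$ and $U_\theta=U_\theta(m_{\mathbf x})$.

Section 3 applies only to extremals of small defect. The next lemma handles the remaining values of $\hat\theta$.

**Lemma 4.1.** *Fix $\Pi$ and $\delta\in(0,1)$. For large $N$, every admissible system with $m_{\mathbf x}\in\mathcal K$ satisfies, outside an event of probability at most $C/N$,*
$$U_{\hat\theta}>U+\delta\quad\Longrightarrow\quad\mathcal C\ge U+\delta/2.$$

*Proof.* Let $\Omega_n$ be the event that $\sup_t|\mathbf W_t|_N^2\le4dT+1$ and that the martingale parts of $\langle\zeta_l,\mu_t\rangle$, for $l\le n$, stay below $1/n$ in absolute value. We remove the null set on which Itô's formula fails for some $\zeta_l$. The inequalities of Doob and Chebyshev give $\mathbb P(\Omega_n^c)\le C_n/N$.

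It suffices to find $n$ such that the implication holds on $\Omega_n$ whenever $N\ge n$. Suppose there is none. For each $n$, choose a violating realization $\mu^n$. Its cost is bounded, and hence so are its energy and its second moments. Define $a^n_t(x)$ as the average control of the particles located at $x$. Jensen's inequality gives $J(\mu^n,a^n)\le\mathcal C$.

Lemma 2.1 produces an admissible limit $(m,a)$, and $\hat\theta\to\theta:=\Pi(m)$ along the subsequence. Lemma 2.3 then gives the contradiction
$$U(m_0)+\delta\le U_\theta(m_0)\le J(m,a)\le U(m_0)+\delta/2.\qquad∎$$

Now fix $\varepsilon,\delta_0\in(0,1/4)$. Take $\Pi=\Pi_\varepsilon$ from Lemma 3.3, and set
$$\delta=(\delta_0/|\Pi|)^2,\qquad\Theta'_N=\{\theta\in\Theta_N:\ U_\theta\le U+\delta\}.$$
The set $\Theta'_N$ is deterministic. For each $\theta\in\Theta_N'$, choose an extremal $m^\theta$ from $m_{\mathbf x}$. Its defect is at most $\delta_0$. We mark the objects associated with it by a superscript $\theta$. Define
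$$E=\{\hat\theta\in\Theta'_N\}\cap\bigcap_{\theta\in\Theta'_N}\mathcal G^\theta,\qquad\mathcal Z^\theta=(1-2\varepsilon)\Big(\mathcal B^\theta+\int_0^T\nu^\theta Y\,dt\Big)+\varepsilon^{-1}\mathcal Q^\theta\ \ge0.$$

**Proposition 4.2.** *For large $N$, every admissible system with $\mathbb E\,\mathcal C\le U+1$ satisfies*
$$\mathbb E\,\mathcal C\ge\mathbb E\Big[\mathbf 1_E\big(U_{\hat\theta}+\mathcal Z^{\hat\theta}\big)+\mathbf 1_{E^c}\big(U+\delta/4\big)\Big]-C\frac{\log N}N.$$

*Proof.* We subtract a martingale term that does not depend on $\theta$:
$$\mathcal M=-\frac{\sqrt2}N\sum_i\int_0^TL_q(X^i_t,\alpha^i_t)\cdot dW^i_t.$$
The expected energy is bounded, so $\mathbb E\mathcal M=0$ and $\mathbb E\mathcal M^2\le C/N$.

Fix $\theta\in\Theta'_N$. By (2.1), the martingale with terminal value $\mathcal M-\mathcal M^{u^\theta}$ has bracket at most $C\mathcal B^\theta/N$. The exponential supermartingale inequality gives
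$$\mathbb P\big(\mathcal M-\mathcal M^{u^\theta}-\varepsilon\mathcal B^\theta>s\big)\le e^{-c\varepsilon Ns},\qquad s>0.$$
So the positive part of this variable is negligible. Use (3.2), Lemma 3.3, and the inequalities $Y\geq0$ and $R_\Psi\ge0$. On $\mathcal G^\theta$ they give
$$\mathcal C-\mathcal M+|\Pi(\mu)-\theta|^2\ge U_\theta+\mathcal Z^\theta-\Xi^\theta,$$
with $\Xi^\theta$ negligible.

These finitely many inequalities hold simultaneously on $E$, so there we may take $\theta=\hat\theta$. We have $|\Pi(\mu)-\hat\theta|^2\le1/N$. With $p=\log N$,
$$\mathbb E\max_\theta|\Xi^\theta|\le|\Theta_N|^{1/p}\max_\theta\|\Xi^\theta\|_{L^p}\le C\frac{\log N}N.\tag{4.1}$$

On $E^c$, outside an event of probability $C/N$, Lemmas 3.2(i) and 4.1 give $\mathcal C\ge U+\delta/2$. There
$$\mathcal C-\mathcal M\ge U+\delta/4-\mathcal M^2/\delta.$$
On the exceptional event, use $\mathcal C-\mathcal M\ge-C-\mathcal M^2$. Taking expectations proves the proposition. ∎

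**Proof of the bounds in Theorem 1 and the lower bound in Theorem 2.** Proposition 4.2 gives $V^N\ge U-C\log N/N$ for large $N$. Bounded $N$ is covered by $V^N\ge-C$ and $U\le C$.

If $\Psi\equiv-1$, the independent particles associated with an optimal pair are admissible. By Lemma 3.2(ii), their expected cost is at most $U+C/N$. ∎

The constant in Theorem 1 is also uniform in the initial time $t_0$. To see this, extend all paths as constants on $[0,t_0]$, and include $t_0$ among the compact parameters in Lemmas 2.1, 2.3 and 4.1.

## 5. The Airy lower bound

From now on $h=N^{-1/3}$. In the setting of §3, put $\hat\psi^i_t=D\Psi'_{\mu_t}(X^i_t)$. Itô's formula gives
$$dY_t=\big[y'(t)+r_t-\langle\hat\psi_t,\beta_t\rangle_N\big]dt+d\mathcal M^Y_t,\qquad d\langle\mathcal M^Y\rangle_t=2h^3\,\mathsf s(\mu_t)\,dt,\tag{5.1}$$
where
$$r_t=\mathsf v_t(m_t)-\mathsf v_t(\mu_t)-\frac1{N^2}\sum_i\operatorname{tr}D_xD_{x'}\frac{\delta^2\Psi}{\delta m^2}(\mu_t,X^i_t,X^i_t).$$
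The last term is $O(1/N)$.

For $w\in C_b^{1,2}([0,T]\times\mathbb R)$ and an extremal, define
$$\mathcal A^-_w=\int_0^T\ \inf_{z:\ \nu(t)z\ge0}\Big[\nu(t)z+\sigma(t)w_{zz}(t,z)-\frac{\kappa(t)}2w_z(t,z)^2\Big]dt.$$
The infimum is over $z\ge0$ if $\nu(t)>0$, and over all of $\mathbb R$ otherwise.

**Lemma 5.1.** *In the setting of §3, there is a martingale $\mathcal M^w$, with bracket at most $C_wh^5$, such that*
$$\mathcal B+\int_0^T\nu Y\,dt\ge h^2\mathcal A_w^--C_w\big(h\sqrt{\mathcal Q}+h^3\big)-|\mathcal M^w_T|.$$

*Proof.* Put $z_t=(Y_t-y(t))/h^2$. Then $\nu Y=h^2\nu z\ge0$. Itô's formula for $h^3w(t,z_t)$ gives
$$\int_0^T\big[-hw_z\langle\hat\psi,\beta\rangle_N+h^2\mathsf s(\mu_t)w_{zz}+hw_zr\big]dt+\mathcal M^w_T=O(h^3),$$
where $\mathcal M^w=\int hw_z\,d\mathcal M^Y$.

For $a=-H_p(x,p)$ and bounded $p,e$, Fenchel's inequality gives
$$\mathfrak b(x,q,p)+e\cdot(q-a)\ge-H(x,p+e)+H(x,p)+e\cdot H_p(x,p)\ge-\tfrac12e\cdot H_{pp}(x,p)e-C|e|^3.$$
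Apply this to each particle with $e=-hw_z\hat\psi^i$, and use the preceding identity. We obtain
$$\mathcal B+\int\nu Y\,dt\ge h^2\int\Big[\nu z_t+\mathsf s(\mu_t)w_{zz}-\tfrac12\mathsf k_t(\mu_t)w_z^2\Big]dt-C_wh\int|r|\,dt-C_wh^3-|\mathcal M^w_T|.$$
Now replace $\mathsf s(\mu_t)$ and $\mathsf k_t(\mu_t)$ by $\sigma(t)$ and $\kappa(t)$. The resulting errors and the term in $r$ are bounded by $C_w(h\sqrt{\mathcal Q}+h^3)$. ∎

**Lemma 5.2.** *For an optimal flow, $\sup_w\mathcal A^-_w\ge\mathcal A$. For fixed $w$, the quantity $\mathcal A_w^-$ is lower semicontinuous under the convergence in Lemma 2.4.*

*Proof.* Fix $\varepsilon\in(0,1)$, and let $p(z)=-(\mathrm{Ai}'/\mathrm{Ai})(z-\omega+\varepsilon)$. On $[0,\infty)$ this function is smooth, is $O(1+\sqrt z)$, and satisfies $z+p'-p^2=\omega-\varepsilon$.

Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,R]$ and to $0$ beyond $2R$, with $|\chi'|\le2/R$. Define $v$ by $v'=\chi p$. For large $R$ and all $z\ge0$,
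$$z+v''-v'^2=\chi(\omega-\varepsilon)+(1-\chi)z+\chi(1-\chi)p^2+\chi'p\ \ge\ \omega-2\varepsilon.$$
Extend $v$ smoothly to $\mathbb R$ so that $v'$ has compact support.

Consider $w(t,z)=c(t)\,v(z/\ell(t))$. On $\{\nu>1/n\}$, take $c=2\sigma/\kappa$ and $\ell=(\gamma/\nu)^{1/3}$. Elsewhere, take $c=0$ and $\ell=1$. On $\{\nu>1/n\}$, the bracket in $\mathcal A_w^-$ equals
$$\gamma^{1/3}\nu^{2/3}\big(s+v''(s)-v'(s)^2\big),\qquad s=z/\ell.$$
Elsewhere its infimum is zero. So the integral is at least $(\omega-2\varepsilon)\int_{\{\nu>1/n\}}\gamma^{1/3}\nu^{2/3}$.

By (2.4), the functions $c,\ell,1/\ell$ are bounded. Approximate $c$ and $\ell$ a.e. by $C^1$ functions with the same bounds. For a.e. $t$, the brackets converge uniformly in $z$. Dominated convergence, followed by $n\to\infty$ and $\varepsilon\to0$, proves the first assertion.

For the second, fix $t$ with $\nu^j(t)\to\nu(t)$. If $\nu(t)>0$, the infima can eventually be restricted to a fixed compact subset of $[0,\infty)$, so they converge. If $\nu(t)=0$, drop the nonnegative term $\nu^j(t)z$. Fatou's lemma concludes. ∎

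**Proposition 5.3.** *In the setting of Theorem 3, any admissible systems with $\mathbb E\,\mathcal C\le U(m_{\mathbf x^N})+1$ satisfy*
$$\mathbb E\,\mathcal C\ge\tilde U_N-o(h^2),\qquad\mathbb E\,\mathcal C\ge U(m_{\mathbf x^N})+h^2\,\mathbb E\tilde{\mathcal A}(\mu)-o(h^2).\tag{5.2}$$

*Proof.* Fix $\varepsilon_1\in(0,1/4)$. By Lemma 5.2 and compactness, there is a finite set $\mathcal W$ such that $\max_{w\in\mathcal W}\mathcal A_w^->\mathcal A-\varepsilon_1$ on $\mathcal S(m_0)$.

By Lemmas 2.4 and 5.2, there is $\delta_0\in(0,1/4)$ with the following property. If an extremal has defect at most $\delta_0$ and starts within $\delta_0$ of $m_0$, then
$$\max_{w\in\mathcal W}\mathcal A^-_w\ge\tilde{\mathcal A}(m')-\varepsilon_1$$
for every $m'\in\mathcal X$ within $\delta_0$ of its flow.

Choose $\varepsilon\le\varepsilon_1$ so small that $C_wh\sqrt{\mathcal Q}\le\varepsilon_1h^2+\varepsilon^{-1}\mathcal Q$ for all $w\in\mathcal W$. Apply Proposition 4.2 with these $\varepsilon$ and $\delta_0$. As in (4.1), the maximum of $|\mathcal M^w_T|$ over $w\in\mathcal W$ and $\theta\in\Theta_N'$ has expectation $O(h^{5/2}\sqrt{\log N})=o(h^2)$.

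Lemma 5.1 therefore gives a variable $\Xi'\ge0$, with $\mathbb E\Xi'=o(h^2)$, such that on $E$
$$\mathcal Z^{\hat\theta}\ge h^2\big(\tilde{\mathcal A}(m')-C\varepsilon_1\big)-\Xi'\tag{5.3}$$
for every $m'$ within $\delta_0$ of $m^{\hat\theta}$. Here $C$ depends only on $\sup|\tilde{\mathcal A}|$.

For the first inequality in (5.2), take $m'=m^{\hat\theta}$, and use $U_{\hat\theta}+h^2\tilde{\mathcal A}(m^{\hat\theta})\ge\tilde U_N$.

For the second, take $m'=\mu$, and use $U_{\hat\theta}\ge U$. If $\mu$ is not within $\delta_0$ of $m^{\hat\theta}$, then (3.1) and the definition of $\mathcal G^{\hat\theta}$ give $\mathcal B^{\hat\theta}\ge c\delta_0^2$ for large $N$. So (5.3) still holds.

On $E^c$, the gap $\delta/4$ dominates all terms of order $h^2$. Let $N\to\infty$, and then $\varepsilon_1\to0$. ∎

## 6. The Airy upper bound

Let $I=(z_-,z_+)$, with $0<z_-<z_+<\infty$. Let $\omega_I$ be the lowest Dirichlet eigenvalue of $-\partial_z^2+z$ on $I$. By the Rayleigh principle, $\omega_I\downarrow\omega$ as $I\uparrow(0,\infty)$. For a positive $\ell\in C^1([0,T])$ and an extremal of defect at most one, define
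$$\mathcal A^+_{I,\ell}=\int_0^T\Big[\omega_I\frac\gamma{\ell^2}+z_+\Big(\nu\ell-\frac\gamma{\ell^2}\Big)^+\Big]dt+C_0z_+\ell(T).$$
This quantity is continuous under the convergence in Lemma 2.4. Moreover, for an optimal flow,
$$\inf_{I,\ell}\mathcal A^+_{I,\ell}\le\mathcal A.\tag{6.1}$$

To prove (6.1), take $\ell=\min\{n,(\gamma/\nu)^{1/3}\}$, with $\ell=n$ where $\nu=0$. By (2.4), this function is bounded away from zero. For this choice the integral is at most $\omega_I\int\gamma^{1/3}\nu^{2/3}+C/n^2$. Approximate $\ell$ boundedly by $C^1$ functions. Then make $\ell(T)$ as small as desired by a modification on a sufficiently short interval. Finally let $n\to\infty$ and $I\uparrow(0,\infty)$.

**Proposition 6.1.** *Fix $\Pi$, $I$ and $\ell$. Uniformly over extremals of defect at most one starting from $m_{\mathbf x}\in\mathcal K$,*
$$V^N(\mathbf x)\le U_\theta(m_{\mathbf x})+h^2\big(\mathcal A^+_{I,\ell}+o(1)\big).$$

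*Proof.* Let $\phi$ be the positive Dirichlet ground state on $I$, with maximum $\phi(z_*)=1$. Put $w=-\log\phi$. Then
$$w\ge0,\qquad w(z_*)=0,\qquad w''-w'^2=\omega_I-z.$$
Near $\partial I$, both $e^w$ and $|w'|$ are comparable to $\operatorname{dist}(z,\partial I)^{-1}$.

*Step 1: the control.* The function $y$ is uniformly Lipschitz. Divide $[0,T]$ into boundedly many closed intervals on which $y$ oscillates by at most $c_0$. Keep those that meet $\{y\le c_0\}$, and merge adjacent ones. Call the resulting intervals $[s_j,t_j]$ *active*.

On active intervals, $y\le2c_0$, so $\sigma,\kappa\ge c$ by (2.4). Elsewhere $y>c_0$. Since $y(0)>2c_0$, we also have $y(s_j)\ge c_0$.

Let $\tau$ be the first time at which $\mathsf d_t$ or $d_1(\bar\mu_t,m_t)$ reaches $\rho_N$, capped at $T$. Let $\mathcal T$ be the set of active times in $[0,\tau]$. At inactive times before $\tau$, use $\alpha^i=a_t(X^i)$.

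On $[s_j,t_j]\cap[0,\tau]$, define $z_t$ by
$$Y_t=(1-e_j)\,y(t)+h^2\ell(t)z_t,\tag{6.2}$$
where $e_j$ is chosen at time $s_j$ so that $z_{s_j}=z_*$. Thus
$$|e_j|\le C\big(|Y_{s_j}-y(s_j)|+h^2\big)\le C\rho_N.$$
Put
$$\xi_t=H_{pp}(\cdot,Du_t)D\psi_t,\qquad\tilde\kappa_t=\langle D\Psi'_{\mu_t}\cdot\xi_t,\mu_t\rangle,$$
$$b_t=-\frac{2h\,\mathsf s(\mu_t)}{\ell(t)}\,w'(z_t),\qquad\tilde r_t=r_t+e_jy'(t)-h^2\ell'(t)z_t.$$
Before $\tau$, we have $\tilde\kappa=\kappa+O(\rho_N)$ and $\mathsf s(\mu_t)=\sigma+O(\rho_N)$. For large $N$ we may therefore use, on $\mathcal T$, the control
$$\alpha^i_t=a_t(X^i_t)-\frac{b_t-\tilde r_t}{\tilde\kappa_t}\,\xi_t(X^i_t).$$
Its coefficients are locally Lipschitz in $\mathbf X$ as long as $z_t\in I$. By (5.1),
$$h^2\ell\,dz=b\,dt+d\mathcal M^Y.\tag{6.3}$$

Put $q=\mathsf s(\mu_t)/(h\ell^2)$, which is comparable to $1/h$ on $\mathcal T$. Then
$$dw(z_t)=q\,(\omega_I-z_t-w'^2)\,dt+d\mathcal N_t,\qquad d\langle\mathcal N\rangle_t=2q\,w'^2dt,\tag{6.4}$$
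for a local martingale $\mathcal N$. The drift is at most $C/h$, so $w(z)$ reaches level $n$ with probability at most $C/(hn)$. Thus $z$ stays in $I$, and the control is well defined up to $\tau$. By (6.2) and the choice of the active intervals, $Y_t\ge ch^2$ on $[0,\tau]$.

After $\tau$, we confine the particles near their current positions, following the idea of [D2]. Give each coordinate $Z$ of $\mathbf X_t-\mathbf X_\tau$ the drift $-2v'(Z)$, where $v(s)=-\log\cos(s/s_0)$ and $s_0=c'h^2$. Since $v''-v'^2=s_0^{-2}$, the computation in (6.4) shows that $|Z|<\pi s_0/2$. It also shows that the conditional expected energy per particle is at most $Ch^{-4}$.

For small $c'$, this keeps $Y>0$. Moreover, $d_1(\mu_t,m_t)\le C$ at all times.

*Step 2: moments of the repulsion.* We claim that
$$\Big\|\int_{\mathcal T}w'(z_t)^2dt\Big\|_{L^p}\le C_p\quad(p<\infty),\qquad\mathbb E\int_{\mathcal T}|w'(z_t)|^{5/2}dt\le C.\tag{6.5}$$

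Put $A=\int_{\mathcal T}q\,w'^2dt$, and let $\mathcal N$ now be the sum of the martingale increments in (6.4) over $\mathcal T$. Since $w\ge0$ and $w(z_{s_j})=0$, we have $A\le C/h+\mathcal N$. Also $\mathbb Ee^{\mathcal N/2-A/4}\le1$. Hence $\mathbb Ee^{A/4}\le e^{C/h}$, so that $\|A\|_{L^p}\le C_p/h$. This is the first bound.

For the second, the drift of $e^{w(z_t)/2}$ is
$$q\,e^{w/2}\Big(\tfrac12(\omega_I-z)-\tfrac14w'^2\Big)\le q\big(C-c|w'|^{5/2}\big).$$
Localize, integrate over $\mathcal T$, and take expectations. This proves (6.5). In particular, the control is square integrable, and the system is admissible.

*Step 3: the repulsion moves the particles by $o(h)$.* The force $b$ has size $h$, but its time integral is smaller. Put $\mathsf B_t=\int_{\mathcal T\cap[0,t]}b\,ds$. Integrating (6.3) and using that $z$ is bounded gives
$$\Big\|\sup_t|\mathsf B_t|\Big\|_{L^p}\le C_p(h^2+N^{-1/2})\le C_pN^{-1/2}.$$

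Let $\chi^i_t=\xi_t(\bar X^i_t)/\max(\kappa(t),c_0/\Lambda)$. By Proposition 2.2, $\xi$ and $\kappa$ are Lipschitz in time, and $\xi$ has two bounded spatial derivatives. So $\chi^i$ is a bounded Itô process with bounded coefficients. Integration by parts gives $\int_0^t\chi^i\,d\mathsf B=\mathsf B_t\chi^i_t-\int_0^t\mathsf B\,d\chi^i$. By the Burkholder–Davis–Gundy inequality,
$$\Big\|\sup_t\Big|\int_0^t\chi\,d\mathsf B\Big|_N\Big\|_{L^p}\le C_pN^{-1/2}.$$

On $\mathcal T$, the vector $(\xi_t(X^i_t)/\tilde\kappa_t)_i$ is within $C\rho_N$ of $\chi_t$ for $|\cdot|_N$. Hence, for $t\le\tau$,
$$\mathsf d_t\le C\int_0^t\mathsf d_s\,ds+C\int_{\mathcal T\cap[0,t]}|\tilde r_s|\,ds+C\rho_N\int_{\mathcal T}|b|\,ds+\Big|\int_0^t\chi\,d\mathsf B\Big|_N.$$
The definition of $\tilde r$ gives
$$|\tilde r_t|\le C\Big(\sup_{s\le t}\mathsf d_s+h^2+|\mathsf v_t(\bar\mu_t)-\mathsf v_t(m_t)|+\sum_j|\Psi(\bar\mu_{s_j})-\Psi(m_{s_j})|\Big).$$
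Apply Gronwall's lemma, Lemma 3.2(ii) and (6.5). Since $N^{-1/2}\le\rho_Nh$, we obtain
$$\Big\|\sup_{t\le\tau}\mathsf d_t\Big\|_{L^p}\le C_p\rho_Nh,\qquad\mathbb E\int_{\mathcal T}\tilde r_t^2\,dt\le C\rho_N^2h^2.\tag{6.6}$$
By Markov's inequality and Lemma 3.2(i), $\mathbb P(\tau<T)\le C_ph^p$ for every $p$. The confinement after $\tau$ therefore contributes $o(h^2)$ to $\mathbb E\mathcal B$.

*Step 4: the cost.* Take expectations in (3.2). On $\{\tau<T\}$, the remainders, $Y$ and $|\Pi(\mu)-\Pi(m)|^2$ are bounded. On $\{\tau=T\}$, use (3.5), (6.6) and Lemma 3.2. The terms $\mathcal R$, $R_\Psi$ and $|\Pi(\mu)-\Pi(m)|^2$ then contribute $o(h^2)$. By (6.2), $Y=h^2\ell z$ on the support of $\lambda$ before $\tau$. Hence
$$\mathbb E\,\mathcal C\le U_\theta+\mathbb E\mathcal B+h^2\,\mathbb E\int_{\mathcal T}\nu\ell z_t\,dt+h^2C_0z_+\ell(T)+o(h^2).\tag{6.7}$$

Put $s=(b-\tilde r)/\tilde\kappa$. By (2.1) and Taylor's formula, the integrand of $\mathcal B$ on $\mathcal T$ is
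$$\tfrac12s^2\big(\kappa+O(\rho_N)\big)+O\big(s^2\min(1,|s|)\big).$$
The last error is at most $C(|b|^{5/2}+\tilde r^2)$. By (6.5) and (6.6),
$$\mathbb E\mathcal B=h^2\,\mathbb E\int_{\mathcal T}\frac\gamma{\ell^2}\,w'(z_t)^2dt+o(h^2).$$

Finally, the weight $c(t)=2\sigma/\kappa$ is Lipschitz on active intervals, and $hcq=\gamma/\ell^2+O(\rho_N)$. Apply (6.4) to $hc(t)w(z_t)$. This process starts from zero on each active interval and stays nonnegative. Since $w\le C(1+w'^2)$, the term involving $c'$ has expectation $O(h)$. Therefore
$$\mathbb E\int_{\mathcal T}\frac\gamma{\ell^2}\,w'^2dt\le\mathbb E\int_{\mathcal T}\frac\gamma{\ell^2}\,(\omega_I-z_t)\,dt+o(1).$$
Insert the last two displays into (6.7), and use $0<z_t<z_+$. ∎

## 7. Completion of the proofs

### The upper bound in Theorem 2

For large $N$, apply Proposition 6.1 to an optimal pair, with $I=(1,2)$ and $\ell\equiv1$. For bounded $N$, use the confining control from time zero with a small fixed $s_0$. This gives $V^N\le C$. ∎

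### Theorem 3

**(b)** The lower bound is (5.2). For the upper bound, choose admissible pairs $(m^N,a^N)$ that attain $\tilde U_N$ to within $1/N$. Then $J(m^N,a^N)\le U(m_{\mathbf x^N})+Ch^2$. It suffices to argue along subsequences. By Lemmas 2.1 and 2.3, we may assume that $m^N\to m^*\in\mathcal S(m_0)$.

Fix $\varepsilon>0$. Observables separate the points of $\mathcal X$. By compactness, there is an observable $\Pi$ such that
$$m\in\mathcal S(m_0),\ \ \Pi(m)=\Pi(m^*)\quad\Longrightarrow\quad\mathcal A(m)<\mathcal A(m^*)+\varepsilon.$$

Put $\theta_N=\Pi(m^N)$, and choose corresponding extremals $\check m^N$ from $m_{\mathbf x^N}$. Since $U_{\theta_N}\le J(m^N,a^N)$, their defects tend to zero, and $\Pi(\check m^N)-\theta_N\to0$. By Lemma 2.4, a subsequence converges to some $\check m\in\mathcal S(m_0)$ with $\Pi(\check m)=\Pi(m^*)$.

By (6.1), choose $I$ and $\ell$ such that $\mathcal A^+_{I,\ell}(\check m)\le\mathcal A(m^*)+2\varepsilon$. Proposition 6.1 gives
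$$V^N(\mathbf x^N)\le J(m^N,a^N)+h^2\big(\mathcal A(m^*)+2\varepsilon+o(1)\big)\le\tilde U_N+h^2\big(2\varepsilon+o(1)\big).$$
Since $\varepsilon$ is arbitrary, (b) follows.

**(a)** Take $\tilde{\mathcal A}$ constant in (b).

**(c)** Put $A_*=\min_{\mathcal S(m_0)}\mathcal A$. By Tietze's theorem, we can choose the extension so that
$$\tilde{\mathcal A}\ge A_*+\min\{1,\operatorname{dist}(\cdot,\mathcal S(m_0))\}.$$
Since $U$ is Lipschitz, $\tilde U_N\ge U(m_0)+h^2A_*-o(h^2)$. The construction in Lemma 2.3, applied to a minimizer of $\mathcal A$, gives the reverse inequality. With (b), this proves the expansion.

For $o(h^2)$-optimal systems, the second inequality in (5.2) now gives $\mathbb E\tilde{\mathcal A}(\mu)\to A_*$. By compactness of $\mathcal S(m_0)$, the function $\tilde{\mathcal A}-A_*$ is bounded away from zero outside any neighbourhood of its zero set. The convergence in probability follows. ∎

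### Corollary 4

Here $L=|q-b_0|^2/4$, $\kappa=2\sigma$ and $\gamma=\sigma$. By (2.2) with the multipliers included, and by convexity of $\Psi$, every admissible pair from $m_0$ satisfies
$$J(m',a')\ge J(m,a)+\tfrac14\int_0^T\langle|a'_t-a_t|^2,m'_t\rangle dt.$$
So the optimal pair is unique.

By Girsanov's theorem, the law $\mathbf Q$ of an admissible system satisfies
$$N\,\mathbb E\,\mathcal C\ge\operatorname{Ent}(\mathbf Q\,|\,\mathbf R^N)\ge-\log\mathbf R^N(E_N).$$
Föllmer's theorem [Fö] represents any law of finite entropy by a drift that gives equality in the first inequality. Apply it to the conditioned law $\mathbf Q^N$. This shows that $\mathbf Q^N$ is optimal and that $NV^N=-\log\mathbf R^N(E_N)$. Theorem 3(a) gives the expansion.

If all particles start from $x_0$, apply (3.2) with $\Pi=0$ to this optimal system. Theorem 2 gives
$$\operatorname{Ent}(\mathbf Q^N\,|\,P^{\otimes N})\le N\,\mathbb E\mathcal B\le N(V^N-U)\le CN^{1/3}.$$
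As in [Cs], exchangeability and superadditivity of entropy bound the entropy of $j$ paths by $CN^{1/3}/\lfloor N/j\rfloor$. ∎

### Optimality of the rates

In both examples, $H=|p|^2$, $F=0$, and all particles start from the origin.

**The logarithm in Theorem 1.** This is the finite-dimensional obstruction noted in [CD]. Let $\chi\in C_c^\infty(\mathbb R;[0,1])$ equal $1$ on $[-1,1]$. Put
$$G(\mu)=g(\langle x_1,\mu\rangle),\qquad g(z)=-\chi(z)\frac{z^2}{4T}.$$
Moving the mean of $x_1$ to $z$ costs at least $z^2/(4T)$, so $U(\delta_0)=0$. By the Cole–Hopf formula,
$$e^{-NV^N}=\sqrt{\frac N{4\pi T}}\int_{\mathbb R} e^{-N(g(z)+z^2/(4T))}dz\ge\sqrt{\frac N{\pi T}}.$$
Hence $V^N-U\le-\frac{\log N}{2N}+\frac CN$.

**The exponent in Theorem 2.** Take $G=0$ and the model constraint of [D1],
$$\Psi(\mu)=\big\langle\sqrt{1+|x|^2},\mu\big\rangle-2.$$
It satisfies (A3), and the optimal flow is unique.

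Suppose that $\nu=0$. By (1.1), $e^{-u}$ solves the backward heat equation. The optimal diffusion is then a Doob transform of $\sqrt2\,W$, and hence a mixture of Brownian bridges. Conditionally on $X_T$, the variable $X_{T/2}$ is Gaussian with covariance $\frac T2I$. Thus $\mathbb E|X_{T/2}|\ge c\sqrt T$, which violates the constraint for large $T$.

For such $T$ we therefore have $\mathcal A(m)>0$, and Theorem 3(a) gives $V^N-U\sim\mathcal A(m)N^{-2/3}$. ∎
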